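\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\chp}{H_{\C}^2}
\newcommand{\cchp}{\overline{H_{\C}^2}}
\newcommand{\calD}{\mathcal D}
\newcommand{\calL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\let\ge=\geqslant
\let\le=\leqslant
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\diag}{diag}
\let\Re=\undefined \DeclareMathOperator{\Re}{Re}

\title[Geometrically Infinite Surface Groups]{Geometrically Infinite Complex Hyperbolic Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct geometrically infinite discrete groups of isometries of the complex hyperbolic plane that are isomorphic to fundamental groups of closed surfaces. This solves a problem posed by M.~Kapovich. The groups exist in every sufficiently large genus, contain no parabolic elements and have non-empty domain of discontinuity. They are built from complex reflections in orthogonal and ultra-parallel complex geodesics.
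\end{abstract}

\maketitle

\section{Introduction}

A \emph{complex hyperbolic surface group} is a discrete subgroup of $\PU(2,1)$ isomorphic to the fundamental group of a closed orientable surface of genus at least~$2$. Many of the known examples come from groups generated by complex reflections. For three reflections, Schwartz~\cite{Sch} conjectured that discreteness and faithfulness are governed by the non-ellipticity of two words. Monaghan, Parker and Pratoussevitch~\cite{MPP} proved criteria of this kind for ultra-parallel triangle groups of type $[m_1,m_2,0]$; see also~\cite{GP,PWX,LX}. In this picture a discrete group can fail to be convex cocompact for only one reason: some element is parabolic.

Surface groups acting on real hyperbolic $3$-space can fail to be convex cocompact for a second reason. They can be geometrically infinite, even when all their non-trivial elements are loxodromic~\cite{Be}. It has been an open problem whether anything similar happens in the complex hyperbolic plane~$\chp$, which contains no copy of real hyperbolic $3$-space. Kapovich~\cite{Ka98} found finitely generated geometrically infinite subgroups of $\PU(2,1)$, but they are not finitely presented and their limit set is the whole sphere. Apanasov conjectured that a finitely generated discrete subgroup of $\PU(2,1)$ with non-empty domain of discontinuity is geometrically finite (\cite{Ap}, Conjecture~4.12). Kapovich asked for a proof that geometrically infinite surface groups exist in $\PU(2,1)$ (\cite{Ka19}, Problem~10.7). Our main result solves this problem, and shows that Apanasov's conjecture fails even for surface groups without parabolic elements.

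\begin{thm}\label{main}
For every sufficiently large $g$ there are uncountably many pairwise non-conjugate complex hyperbolic surface groups $\Sigma$ of genus~$g$ such that
\begin{enumerate}[(a)]
\item $\Sigma$ is geometrically infinite;
\item every non-trivial element of $\Sigma$ is loxodromic;
\item the domain of discontinuity of $\Sigma$ is non-empty.
\end{enumerate}
Each of these groups has Toledo invariant~$0$ and lies in a convex cocompact subgroup of $\PU(2,1)$.
\end{thm}

The construction has two steps. The first is an explicit reflection group. Let $\omega=e^{i\pi/4}$ and consider the following $48$ unit vectors in~$\C^2$:
$$V=\left\{\omega^k(1,0),\ \ \omega^k(0,1),\ \ \tfrac{\omega^k}{\sqrt2}(1,i^{\ell})\ \Big|\ k,\ell\in\Z\right\}.$$
Write $(y,v)=y_1\bar v_1+y_2\bar v_2$. Let $L$ be the graph with vertex set $V$ in which $u$ and $v$ are adjacent when $(u,v)=1/\sqrt2$. We use the ball $\{\sqrt2\,|y|^2<1\}$ as a model of $\chp$, and denote by $I_v$ the complex reflection of order~$2$ in the complex geodesic $\{\sqrt2\,(y,v)=1\}$.

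\begin{thm}\label{fibre}
\begin{enumerate}[(a)]
\item The reflections $I_v$, $v\in V$, generate a convex cocompact subgroup of $\PU(2,1)$ isomorphic to the right-angled Coxeter group of~$L$.
\item The subgroup generated by the $46$ reflections with $v\ne(1,0),(0,1)$ has a torsion-free subgroup $G=F\rtimes\Z$ of index~$8$, where $F$ is free of rank~$85$.
\item The group $G$ is convex cocompact and its domain of discontinuity is non-empty and connected. The group $F$ is not convex cocompact.
\end{enumerate}
\end{thm}

The second step turns the free group $F$ into a closed surface group. For $m\ge2$ let
$$Q_m=\big\<w,\ r_j\ (j\in\Z)\ \big|\ r_j^2=(r_jr_{j+1})^2=1,\ \ wr_jw^{-1}=r_{j+2m}\big\>.$$
This is the orbifold group of an annulus in which one boundary circle represents $w$ and the other consists of $2m$ mirrors meeting at right angles. Such an annulus can be attached along any non-trivial element:

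\begin{thm}\label{necklace}
Let $G<\PU(2,1)$ be torsion-free and convex cocompact, with non-empty connected domain of discontinuity, and let $w\in G\setminus\{1\}$. For all sufficiently large $m$ the inclusion of $G$ extends to a faithful representation of $G*_{\<w\>}Q_m$ that sends each $r_j$ to a complex reflection. Its image is convex cocompact and has non-empty domain of discontinuity. The representation can be varied so that the translation length of $r_0r_2$ takes all values in an interval.
\end{thm}

Several of the ideas have a history. Fibre subgroups were used by Kapovich and Potyagailo~\cite{KP} to build geometrically infinite groups in real hyperbolic $4$-space. We find our fibration by Bestvina--Brady Morse theory~\cite{BB}, in the way that Jankiewicz, Norin and Wise~\cite{JNW} apply it to right-angled Coxeter groups. Right-angled polygon groups generated by complex reflections were studied by Granier~\cite{Gr}. Necklaces of small spheres go back to Gromov, Lawson and Thurston~\cite{GLT}, and were used in~$\chp$ by Dutenhefner and Gusevskii~\cite{DG}. The walls in the proof of Theorem~\ref{necklace} are the packs of Will~\cite{Wi} and of Parker and Platis~\cite{PP}.

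Section~\ref{sec-basics} collects the background. In section~\ref{sec-config} we describe the graph~$L$ and the $48$ reflections. In section~\ref{sec-discr} we find their Dirichlet domain and prove Theorem~\ref{fibre}(a), and in section~\ref{sec-fibre} we prove the rest of Theorem~\ref{fibre}. Section~\ref{sec-necklace} contains the proof of Theorem~\ref{necklace}. In section~\ref{sec-problem} we deduce Theorem~\ref{main} and discuss what remains open.

\section{Basics}\label{sec-basics}

General references are \cite{Gol} for complex hyperbolic geometry, \cite{Bo,Ka19} for discrete groups and \cite{Da} for Coxeter groups.

\subsection{Complex hyperbolic plane:}
Fix a Hermitian form $\<\cdot,\cdot\>$ of signature $(2,1)$ on~$\C^3$. The points of $\chp$ and of $\partial\chp$ are the negative and the null lines respectively, and we write $\cchp$ for their union. If $z$ is negative and $\<p,p\>=-1$, then $|\<z,p\>|$ is, for fixed~$z$, a proper increasing function of the distance between $[z]$ and~$[p]$. The complex tangent lines of the sphere $\partial\chp$ form an invariant contact structure. A regular curve tangent to it is called \emph{Legendrian}.

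On the closed unit ball of $\C^2$ the function
$$\varrho(x,x')=|1-(x,x')|^{1/2}$$
satisfies the triangle inequality (\cite{Ru}, Proposition~5.1.2).

\subsection{Complex reflections:}
A positive vector $c$ is the \emph{polar vector} of the complex geodesic $\{[z]\mid\<z,c\>=0\}$. The reflection of order~$2$ in this complex geodesic is represented by
$$z\mapsto z-2\frac{\<z,c\>}{\<c,c\>}\,c.$$
Two complex geodesics with unit polar vectors $c,c'$ are orthogonal if $\<c,c'\>=0$, and then the reflections commute. They are ultra-parallel if $|\<c,c'\>|>1$. In that case their distance is an increasing function of $|\<c,c'\>|$, and exactly one complex geodesic is orthogonal to both.

\subsection{Convex cocompact groups:}
Let $\Gamma<\PU(2,1)$ be discrete, with limit set $\Lambda(\Gamma)$ and domain of discontinuity $\Omega(\Gamma)=\partial\chp\setminus\Lambda(\Gamma)$. We only need groups with more than one limit point. The closure in $\cchp$ of the convex hull of $\Lambda(\Gamma)$ meets $\partial\chp$ exactly in~$\Lambda(\Gamma)$. The group is \emph{convex cocompact} if the following equivalent conditions hold:
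\begin{enumerate}[(i)]
\item $\Gamma$ acts cocompactly on the convex hull of $\Lambda(\Gamma)$;
\item $(\chp\cup\Omega(\Gamma))/\Gamma$ is compact;
\item $\Gamma$ is finitely generated and its orbit maps are quasi-isometric embeddings.
\end{enumerate}
Such a group has no parabolic elements, and it is word hyperbolic with boundary homeomorphic to~$\Lambda(\Gamma)$. By~(iii), its finitely generated undistorted subgroups are convex cocompact. A discrete group without parabolic elements is geometrically finite if and only if it is convex cocompact~\cite{Bo}.

\subsection{Right-angled Coxeter groups:}
For a graph $\calL$, the group $W(\calL)$ has one generator of order~$2$ for each vertex, with the relations that adjacent generators commute. Our graphs have no triangles, so by a \emph{clique} we mean a vertex or an edge, viewed as a set of vertices. We identify a clique with the product of its generators. Every non-trivial element of finite order is conjugate to a clique. The group of a full subgraph is a retract of $W(\calL)$, and hence undistorted.

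For finite $\calL$ the group $W(\calL)$ acts properly and cocompactly on its \emph{Davis complex}. This is a contractible square complex whose $1$-skeleton is the Cayley graph and whose vertex links are copies of~$\calL$.

\section{A Configuration of 48 Complex Geodesics}\label{sec-config}

The set $V$ spans six complex lines. These are the vertices of a regular octahedron $O$ in the sphere $\C P^1$. Recall that if two unit vectors $x,x'$ give points of this sphere at angle~$\theta$, then $|(x,x')|=\cos(\theta/2)$.

Let $\mathcal S<\U(2)$ be the group generated by
$$\begin{pmatrix}\omega&0\\0&\omega\end{pmatrix},\qquad \begin{pmatrix}1&0\\0&i\end{pmatrix},\qquad\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}.$$
It preserves $V$, acts transitively on it and induces the full rotation group of~$O$. The neighbours of $(1,0)$ in $L$ are the four vectors $(1,i^\ell)/\sqrt2$, and the second generator permutes them cyclically. Hence $\mathcal S$ is transitive on the oriented edges of~$L$.

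\begin{lem}\label{lem-graph}
The graph $L$ is a covering of degree~$8$ of the $1$-skeleton of~$O$. The preimage of the boundary of each face of $O$ is a single cycle of length~$24$. In particular $L$ has $96$ edges and no triangles.
\end{lem}

\begin{proof}
The vertex $(1,0)$ has exactly one neighbour over each of the four adjacent vertices of~$O$. By symmetry $L$ is a covering, and multiplication by $\omega$ is a deck transformation that is transitive on the fibres. The path
$$(1,0),\qquad\tfrac1{\sqrt2}(1,1),\qquad\tfrac{\omega^{-1}}{\sqrt2}(1,i),\qquad\omega^{-1}(1,0)$$
lies over the boundary of a face. As $\omega^{-1}$ has order~$8$, the preimage of this boundary is connected. The group $\mathcal S$ is transitive on the faces.
\end{proof}

In sections~\ref{sec-config}--\ref{sec-fibre} we use the Hermitian form
$$\<z,z'\>=\sqrt2\,(z_1\bar z'_1+z_2\bar z'_2)-z_3\bar z'_3$$
and the base point $o=(0,0,1)$. The reflection $I_v$ has polar vector $c_v=(v,1)$, and
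$$\<c_u,c_v\>=\sqrt2\,(u,v)-1.$$
Thus adjacent vertices give commuting reflections. We obtain a linear representation $g\mapsto I_g$ of $W=W(L)$ that preserves the form.

\begin{lem}\label{lem-arith}
The image of this representation is discrete.
\end{lem}

\begin{proof}
We have $I_v(z)=z-2(\sqrt2+1)\<z,c_v\>c_v$ and $\sqrt2\,v\in\Z[\omega]^2$, so the entries of $I_v$ lie in $\Z[\omega]$. The Galois automorphism $\omega\mapsto-\omega$ changes the sign of $\sqrt2$ and makes the form definite. Hence the Galois conjugates of the entries of all $I_g$ are uniformly bounded. Only finitely many elements of $\Z[\omega]$ are bounded by a given constant together with their conjugates.
\end{proof}

\section{Discreteness Results}\label{sec-discr}

To identify the group we study its Dirichlet domain. For a clique $\sigma$ let
$$B_\sigma=\big\{[z]\in\cchp\ \big|\ |\<z,I_\sigma o\>|\le|\<z,o\>|\big\},$$
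and let $m_\sigma$ be the unit vector in the direction of $\sum_{v\in\sigma}v$. Note that
\begin{equation}\label{eq-orbit}
I_\sigma o=o+\frac2{\sqrt2-1}\sum_{v\in\sigma}c_v\ne o.
\end{equation}
We write points of $\cchp$ as $z=(y,1)$ and put $x=2^{1/4}y$, so that $|x|\le1$.

\begin{lem}\label{lem-radius}
If $[z]\in B_\sigma$, then $\varrho(x,m_\sigma)<0.42$ when $\sigma$ is a vertex, and $\varrho(x,m_\sigma)<0.31$ when $\sigma$ is an edge.
\end{lem}

\begin{proof}
By~\eqref{eq-orbit} we have $I_\sigma o=(2^{-1/4}b\,m_\sigma,a)$, where $a=3+2\sqrt2$ for a vertex, $a=5+4\sqrt2$ for an edge, and $b=\sqrt{a^2-1}$. Put $\alpha=(x,m_\sigma)$. The condition $[z]\in B_\sigma$ reads $|a-b\alpha|\le1$. Since $|\alpha|\le1$, we have $2(1-\Re\alpha)\ge|1-\alpha|^2$, and therefore
\begin{align*}
1\ge|a-b\alpha|^2&=(a-b)^2+2b(a-b)(1-\Re\alpha)+b^2|1-\alpha|^2\\
&\ge(a-b)^2+ab\,|1-\alpha|^2.
\end{align*}
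As $1-(a-b)^2=2b(a-b)$, this gives $\varrho(x,m_\sigma)^4\le2(1-b/a)$. The right-hand side is less than $0.03<0.42^4$ for a vertex and less than $0.009<0.31^4$ for an edge.
\end{proof}

By the triangle inequality, $B_\sigma$ and $B_\tau$ are disjoint as soon as
$$|1-(m_\sigma,m_\tau)|\ge
\begin{cases}
0.7056&\text{for two vertices,}\\
0.5329&\text{for a vertex and an edge,}\\
0.3844&\text{for two edges.}
\end{cases}\eqno(*)$$
The next lemma contains all the remaining computations.

\begin{lem}\label{lem-local}
Let $\sigma,\tau$ be cliques and $[z]\in B_\sigma\cap B_\tau$. Then one of the following holds:
\begin{enumerate}[(a)]
\item $\sigma\cup\tau$ is a clique;
\item there is a vertex $v$ such that $\sigma\cup\{v\}$ and $\tau\cup\{v\}$ are cliques and $|\<z,I_vo\>|<|\<z,o\>|$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\sigma\cup\tau$ is not a clique. We use the symmetries in $\mathcal S$ freely.

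\smallskip\noindent\emph{Two vertices.}
For distinct non-adjacent vertices $u,u'$ the product $(u,u')$ equals $0$, $\omega^k$ or $\omega^k/\sqrt2$, with $\omega^k\ne1$. Hence $|1-(u,u')|\ge1/\sqrt2>0.7056$, and $B_u\cap B_{u'}=\varnothing$ by~$(*)$. So this case does not occur.

\smallskip\noindent\emph{Two edges.}
If their images in $O$ have no common vertex, then the midpoints of these images are at angle at least $2\pi/3$. Hence $|(m_\sigma,m_\tau)|\le1/2$ and $(*)$ holds, a contradiction. Otherwise we may assume that $\sigma=\{v,u\}$ and $\tau=\omega^k\{v,u'\}$, where $v=(1,0)$, $u=(1,1)/\sqrt2$ and $u'=(1,i^\ell)/\sqrt2$. Then
$$(m_\tau,m_\sigma)=\omega^k\left(\cos^2\tfrac\pi8+i^\ell\sin^2\tfrac\pi8\right).$$
The argument of the bracket is less than $10^\circ$ in absolute value. If $\omega^k\ne1$, it follows that $|1-(m_\tau,m_\sigma)|\ge\sin35^\circ>0.57$, and $(*)$ holds again.

Hence $\sigma=\{v,u\}$ and $\tau=\{v,u'\}$, with $u,u'$ distinct and non-adjacent. If $|\<z,I_vo\>|\ge|\<z,o\>|$, then $[I_vz]\in B_u\cap B_{u'}$, which is impossible. Thus (b) holds.

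\smallskip\noindent\emph{A vertex $\sigma=\{u\}$ and an edge $\tau$.}
First take $\tau=\{(1,0),(1,1)/\sqrt2\}$, so that $m_\tau=(\cos\frac\pi8,\sin\frac\pi8)$. The product $(u,m_\tau)$ is one of
$$\omega^k\cos\tfrac\pi8,\qquad\omega^k\sin\tfrac\pi8,\qquad\omega^ke^{\pm i\pi/8}/\sqrt2.$$
These numbers are at distance more than $0.6$ from~$1$, except for $\cos\frac\pi8$ and $e^{\pm i\pi/8}/\sqrt2$. The first exception means that $u\in\tau$. The second means that $u=(1,\pm i)/\sqrt2$ or $u=\omega^{\mp1}(1,\pm i)/\sqrt2$. Then $u$ is adjacent to an endpoint $v$ of $\tau$, and $\sigma\cup\tau$ projects onto the vertices of a face of~$O$. After applying another symmetry we may therefore assume that
$$\tau=\{v,u'\},\quad v=(1,0),\quad u=\tfrac1{\sqrt2}(1,e),\quad u'=\tfrac1{\sqrt2}(1,e'),$$
where $e$ is a power of $i$ and $e'=\pm ie$.

Write $s=\sqrt2$ and put
$$p=\frac{sy_1-1}{s(1-y_1)},\qquad q=\frac{y_2}{1-y_1}.$$
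The identity $(s-1)(s|y_1|^2-1)=|sy_1-1|^2-s|1-y_1|^2$ turns the condition $s|y|^2\le1$ into
\begin{equation}\label{eq-ball}
s|p|^2+(s-1)|q|^2\le1.
\end{equation}
By~\eqref{eq-orbit}, the products of $z$ with $o$, $I_vo$, $I_\sigma o$ and $I_\tau o$ are equal to $-s(1-y_1)/(s-1)$ times
$$1+p,\qquad1-p,\qquad A=1+s-s\bar eq+p,\qquad A'=1+s-s\bar e'q-p$$
respectively. Suppose that (b) fails. Then $|A|,|A'|\le|1+p|\le|1-p|$, and the parallelogram law gives
$$\left|\frac{A+A'}2\right|^2+\left|\frac{A-A'}2\right|^2\le1+|p|^2.$$
Since $s|e\pm e'|=2$, the left-hand side is at least $(1+s-|q|)^2+(|q|-|p|)^2$. Hence
$$(1+s-|q|)^2+|q|^2-2|p||q|\le1.$$
But the first two terms add up to at least $(1+s)^2/2>2.9$, while \eqref{eq-ball} gives $2|p||q|\le(s(s-1))^{-1/2}<1.4$. This is a contradiction.
\end{proof}

We now pass from this local statement to a global one. The argument is a combinatorial form of Poincar\'e's polyhedron theorem. Call $g$ and $g\sigma$ \emph{neighbours} in $W$ whenever $\sigma$ is a clique. For $[z]\in\cchp$ define the \emph{height}
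$$h_z(g)=|\<z,I_go\>|.$$
Call $[z]\in\chp$ \emph{generic} if it is not equidistant from two distinct points of the orbit of~$[o]$. Generic points are dense. For a generic point, neighbours have different heights by~\eqref{eq-orbit}.

\begin{lem}\label{lem-peak}
Let $[z]$ be generic. If $g\in W$ is lower than all its neighbours, then it is lower than all other elements of~$W$.
\end{lem}

\begin{proof}
Suppose that $g'\ne g$ and $h_z(g')\le h_z(g)$. By Lemma~\ref{lem-arith}, the function $h_z$ takes finitely many values below any given bound. So among the paths of neighbours from $g$ to $g'$ we can choose one whose maximal height is least, and which attains this height as few times as possible.

The maximal height exceeds $h_z(g)$. It is therefore attained at an interior vertex $k$ of the path, and the adjacent vertices $k\sigma$ and $k\tau$ are strictly lower. Apply Lemma~\ref{lem-local} to $I_k^{-1}z$. In case~(a) the elements $k\sigma$ and $k\tau$ are equal or neighbours. In case~(b) each of them is equal to or a neighbour of $kv$, which is strictly lower than~$k$. In both cases the path can avoid this visit to $k$ by using only lower elements. This contradicts its choice.
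\end{proof}

\noindent{\bf Proof of Theorem~\ref{fibre}(a):}
For a generic point near $[o]$, the identity is lower than its neighbours. By Lemma~\ref{lem-peak} we have $[I_go]\ne[o]$ for all $g\ne1$. Thus $W$ acts faithfully, and by Lemma~\ref{lem-arith} it acts discretely. Consider the compact set
$$D=\big\{[z]\in\cchp\ \big|\ h_z(\sigma)\ge h_z(1)\text{ for all cliques }\sigma\big\}.$$
Every point of $\chp$ has a translate in~$D$. If $D$ contains no limit point, then it meets the convex hull of the limit set in a compact subset of~$\chp$, and $W$ is convex cocompact.

So let $[z]\in D\cap\partial\chp$. Let $S$ be the finite set consisting of $1$ and the cliques $\sigma$ with $h_z(\sigma)=h_z(1)$. We claim that every neighbour of an element of $S$ lies in $S$ or is strictly higher. For the neighbours of $1$ this is clear. Let $\sigma\in S$ be a clique and suppose that $h_z(\sigma\tau)\le h_z(\sigma)$. Then $[I_\sigma z]\in B_\sigma\cap B_\tau$. Case~(b) of Lemma~\ref{lem-local} would give $h_z(\sigma v)<h_z(1)$, where $\sigma v$ is $1$ or a clique. This contradicts $[z]\in D$. Hence $\sigma\cup\tau$ is a clique, so $\sigma\tau$ is $1$ or a clique, and it lies in~$S$. This proves the claim.

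By continuity, for all $[z']$ in some open neighbourhood of $[z]$, the neighbours of $S$ outside $S$ are higher than all elements of~$S$. If $[z']$ is generic, Lemma~\ref{lem-peak} shows that the orbit point closest to $[z']$ is $[I_go]$ for some $g\in S$. Hence the neighbourhood contains only finitely many orbit points, and $[z]$ is not a limit point.\qed

\section{A Geometrically Infinite Free Group}\label{sec-fibre}

Let $L'$ be obtained from $L$ by deleting the vertices $(1,0)$ and $(0,1)$. Let $W'=W(L')$ and let $X$ be its Davis complex. Label the vertices of $O$ by $\pm e_1,\pm e_2,\pm e_3\in\R^3$, so that the deleted vertices lie over $e_3$ and~$-e_3$.

Let a generator lying over $\pm e_k$ act on $\R^3$ by the reflection $t_k\mapsto\pm1-t_k$, leaving the other two coordinates fixed. Adjacent generators change different coordinates, so this defines an action of~$W'$. The orbit map $g\mapsto g(0)$ extends to an equivariant map $X\to\R^3$ that takes squares affinely to unit squares. Let $\mu:X\to\R$ be its composition with $t_1+t_2+t_3$. This function takes integer values at the vertices and changes by $\pm1$ along every edge.

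The \emph{ascending link} of a vertex is the full subgraph of its link spanned by the edges along which $\mu$ increases. The \emph{descending link} is defined in the same way.

\begin{lem}\label{lem-links}
Every ascending and every descending link is a path with $23$ vertices.
\end{lem}

\begin{proof}
Let $g\in W'$ have linear part $\diag(\eps_1,\eps_2,\eps_3)$. The edge from $g$ to $gv$ is ascending exactly when $v$ lies over one of $\eps_1e_1,\eps_2e_2,\eps_3e_3$. So the ascending link is the part of $L'$ over the boundary of a face of~$O$, and the descending link is the part over the opposite face. By Lemma~\ref{lem-graph} the part of $L$ over a face is a cycle of length~$24$. It contains exactly one of the two deleted vertices.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{fibre}(b) and (c):}
Let $G<W'$ consist of the elements with trivial linear part. It has index~$8$. It is torsion-free, because cliques have non-trivial linear part. There is a surjective homomorphism $\phi:G\to2\Z$ with $\mu(g\xi)=\mu(\xi)+\phi(g)$ for $\xi\in X$. Let $F$ be its kernel, so that $G=F\rtimes\Z$.

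We use the Morse lemma of Bestvina and Brady (\cite{BB}, Corollary~2.6): if all ascending and descending links are contractible, then the inclusion of a level set is a homotopy equivalence. By Lemma~\ref{lem-links}, the graph $T=\mu^{-1}(1/2)$ is a tree. The group $F$ acts freely on it, and $T/F$ is the level set of $1/2$ for the induced map $X/G\to\R/2\Z$.

The complex $X/G$ has $8$ vertices, and $\mu$ is even at $4$ of them. The graph $T/F$ has one vertex for each edge that ascends from an even vertex, which gives $4\cdot23=92$ vertices. It has one edge for each square, which gives $8\cdot22=176$ edges. Hence $F$ is free of rank $1-92+176=85$. This proves~(b).

The group $G$ is undistorted in $W$, so it is convex cocompact. It has cohomological dimension at most~$2$. For a torsion-free hyperbolic group, the dimension of the boundary is one less than the cohomological dimension~\cite{BM}. Hence $\dim\Lambda(G)\le1$. The complement of a closed set of dimension at most~$1$ in the $3$-sphere is non-empty and connected (\cite{HW}, Theorem~IV.4).

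Finally, $F$ is an infinite normal subgroup of $G$, so $\Lambda(F)=\Lambda(G)$. If $F$ acted cocompactly on the convex hull of this set, it would have finite index in~$G$. Hence $F$ is not convex cocompact.\qed

\section{Necklaces of Complex Reflections}\label{sec-necklace}

In this section $G$ and $w$ are as in Theorem~\ref{necklace}, and $E=\chp\cup\Omega(G)$. The quotient $E/G$ is a compact smooth manifold with boundary. We start with a combination lemma, based on the ping-pong argument of Tits for Coxeter groups.

\begin{lem}\label{lem-pingpong}
Let $G$ act on a graph $\calL$ without triangles, freely on the vertices and with finitely many orbits of vertices. Suppose that a complex reflection $R_\alpha$ of order~$2$ and a compact set $K_\alpha\subset E$ are assigned equivariantly to each vertex~$\alpha$, such that
\begin{enumerate}
\item $K_\alpha\cup R_\alpha K_\alpha=\cchp$;
\item if $\alpha$ and $\beta$ are adjacent, then $R_\alpha$ and $R_\beta$ commute and $R_\beta K_\alpha=K_\alpha$;
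\item if $\alpha$ and $\beta$ are distinct and non-adjacent, then $K_\alpha\cap K_\beta=\varnothing$;
\item the sets $K_\alpha$ do not cover $\Omega(G)$.
\end{enumerate}
Then the natural map $W(\calL)\rtimes G\to\PU(2,1)$ is injective. Its image $\Gamma$ is convex cocompact and $\Omega(\Gamma)\ne\varnothing$.
\end{lem}

\begin{proof}
The family $\{K_\alpha\}$ is locally finite in~$E$. Let $H_\alpha$ be the complement of $R_\alpha K_\alpha$ in~$\cchp$. It is an open subset of $K_\alpha$, and $R_\alpha H_\alpha$ is the complement of~$K_\alpha$. Put
$$\calD=E\setminus\bigcup K_\alpha,\qquad\calD^+=E\setminus\bigcup H_\alpha.$$
Both sets are $G$-invariant. The set $\calD$ is open and non-empty, and $\calD^+/G$ is compact.

We claim that, for $n\in W(\calL)$, we have $n\calD\subset H_\alpha$ if some reduced word for $n$ begins with $\alpha$, and $n\calD\subset R_\alpha H_\alpha$ otherwise. This holds for $n=1$, and we use induction on the length. If $n=\alpha n'$ is reduced, then no reduced word for $n'$ begins with $\alpha$, and the claim for $n$ and $\alpha$ follows. Now suppose that no reduced word for $n$ begins with $\alpha$, and let $n=\beta n'$ be reduced. If $\beta$ is adjacent to $\alpha$, then no reduced word for $n'$ begins with~$\alpha$, and $R_\beta$ preserves $R_\alpha H_\alpha$. If it is not, then $n\calD\subset H_\beta$, which is disjoint from~$K_\alpha$. This proves the claim.

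In particular $n\calD\cap\calD^+=\varnothing$ for $n\ne1$. As $G$ acts freely and properly on $\calD$, the group $W(\calL)\rtimes G$ acts faithfully and discretely. Moreover, for a point $x\in\calD\cap\chp$ we have $\Gamma x\cap\calD^+=Gx$.

Let $z\in\calD^+$ and $\sigma=\{\alpha\mid z\in K_\alpha\}$. By~(3), $\sigma$ is empty or a clique, so it generates a finite group~$W_\sigma$. For $\alpha\in\sigma$ the point $z$ lies in $K_\alpha\cap R_\alpha K_\alpha$, which is $W_\sigma$-invariant. Hence every point of $W_\sigma z$ lies in $E$, and in $K_\alpha$ for all $\alpha\in\sigma$. It lies in no other $K_\beta$: use (3) if $\beta$ is non-adjacent to some element of $\sigma$, and (2) otherwise. Given $z'$ near $z$, apply to it those $R_\alpha$, $\alpha\in\sigma$, for which $z'\in H_\alpha$. By~(2) and local finiteness, the resulting point lies in~$\calD^+$. Thus $W_\sigma\calD^+$ is a neighbourhood of~$z$.

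This neighbourhood meets $\Gamma x$ only in $W_\sigma Gx$. Since $W_\sigma z\subset E$, the point $z$ is not a limit point of~$\Gamma$. So $\calD^+\subset\chp\cup\Omega(\Gamma)$, and $\Omega(\Gamma)\ne\varnothing$ by~(4). The image of $\calD^+$ in the connected Hausdorff space $(\chp\cup\Omega(\Gamma))/\Gamma$ is compact and open. It is therefore the whole space.
\end{proof}

\subsection{The straight necklace:}
From now on we use the form $\<z,z'\>=z_1\bar z'_3+z_2\bar z'_2+z_3\bar z'_1$. Let $0=[0:0:1]$ and $\infty=[1:0:0]$. The horizontal Heisenberg translations and the dilations are
$$T_s=\exp(sN)=\begin{pmatrix}1&-2s&-2s^2\\0&1&2s\\0&0&1\end{pmatrix},\qquad\delta_\eps=\diag(\eps,1,\eps^{-1}).$$
For $j\in\Z$ let $C_j^*$ be the complex geodesic with unit polar vector
$$c_j^*=T_j\,\tfrac1{\sqrt2}(1,0,1)=\tfrac1{\sqrt2}(1-2j^2,\,2j,\,1).$$
Then $\<c_j^*,c_k^*\>=1-(j-k)^2$. So consecutive complex geodesics are orthogonal and all other pairs are ultra-parallel.

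Let $P\subset\chp$ be the real hyperbolic plane defined by the real vectors. Its boundary consists of $\infty$ and the points $[-t^2:\sqrt2\,t:1]$, $t\in\R$. The complex geodesic $C_j^*$ meets $P$ in the geodesic with endpoints $t=\sqrt2\,j\pm1$. The nearest point projection to $P$ extends to a continuous retraction $\cchp\to\overline P$, which commutes with the isometries preserving~$P$. Let $K^*$ be the preimage of the closed half-plane in $\overline P$ that lies over the interval $-1\le t\le1$. This compact set has the following properties:
\begin{enumerate}[(K1)]
\item $K^*$ and its image under the reflection in $C_0^*$ cover $\cchp$;
\item $K^*$ is invariant under every reflection of order $2$ whose polar vector is real and orthogonal to~$c_0^*$;
\item $\infty\notin K^*$, and $K^*\cap T_\ell K^*=\varnothing$ for all integers $\ell$ with $|\ell|\ge2$.
\end{enumerate}
Indeed, the reflections in (K1) and (K2) act on $P$ as the reflections in the geodesic $C_0^*\cap P$ and in a geodesic orthogonal to it. The second part of (K3) holds because $2\sqrt2>2$.

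We also need such a set for a slightly bent necklace. Let $(C_{-1},C_0,C_1,C_2)$ be close to $(C^*_{-1},C^*_0,C^*_1,C^*_2)$, with $C_0$ orthogonal to $C_{\pm1}$. Choose unit polar vectors such that $\<c_{-1},c_1\>$, $\<c_{-1},c_2\>$ and $\<c_0,c_2\>$ are real and negative. This determines the four vectors up to a common factor. The vectors $c_0$, $c_1+c_{-1}$ and $c_1-c_{-1}$ form an orthogonal basis. Let
$$b=b(C_{-1},C_0,C_1,C_2)\in\PU(2,1)$$
be the isometry that takes $c^*_0$, $c^*_1+c^*_{-1}$ and $c^*_1-c^*_{-1}$ to positive multiples of these vectors. It depends continuously and equivariantly on the quadruple, and it is the identity for the straight necklace. By (K1), the set $bK^*$ and its image under the reflection in $C_0$ cover~$\cchp$. By (K2), the set $bK^*$ is invariant under the reflections in~$C_{\pm1}$.

\subsection{Following a Legendrian curve:}
Since $\Omega(G)$ is connected, it contains a path from a point to its image under~$w$. This path projects to a loop in the contact manifold $\Omega(G)/G$. Every loop in a contact $3$-manifold is homotopic to a smooth Legendrian knot (\cite{Ge}, Theorem~3.3.1). So there is a smooth Legendrian curve
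$$\lambda:\R\to\Omega(G),\qquad\lambda(t+1)=w\lambda(t),$$
that induces an embedding of $\R/\Z$ into $\Omega(G)/G$.

The group $\PU(2,1)$ is transitive on the non-zero vectors tangent to the contact structure, and the stabiliser of such a vector is a connected unipotent group. We can therefore choose a smooth family $k_t\in\PU(2,1)$, with $k_{t+1}=wk_t$, such that the curve $s\mapsto k_tT_s(0)$ has position $\lambda(t)$ and velocity $\lambda'(t)$ at $s=0$. Put
$$\eps=\frac1{2m},\qquad a_j=k_{j\eps}\,\delta_\eps\quad(j\in\Z),$$
so that $a_{j+2m}=wa_j$.

\begin{lem}\label{lem-rescale}
For each $\ell\in\Z$ we have $a_j^{-1}a_{j+\ell}\to T_\ell$ as $m\to\infty$, uniformly in~$j$.
\end{lem}

\begin{proof}
The element $Y_t=k_t^{-1}\dot k_t$ of the Lie algebra is periodic in~$t$. By the choice of $k_t$, the vector field $Y_t-N$ vanishes at~$0$, so $Y_t-N$ is a lower triangular matrix. Since $\eps\,\delta_\eps^{-1}N\delta_\eps=N$, it follows that $\eps\,\delta_\eps^{-1}Y_t\,\delta_\eps=N+O(\eps)$, uniformly in~$t$. Hence the path $\kappa(s)=\delta_\eps^{-1}k_t^{-1}k_{t+\eps s}\,\delta_\eps$ satisfies $\kappa(0)=1$ and $\kappa^{-1}\kappa'=N+O(\eps)$. It therefore converges to $T_s$, uniformly in~$t$. Now take $t=j\eps$ and $s=\ell$.
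\end{proof}

\noindent{\bf Proof of Theorem~\ref{necklace}:}
For even $j$ let $C_j=a_jC_0^*$. By Lemma~\ref{lem-rescale}, consecutive ones among these are ultra-parallel when $m$ is large. For odd $j$ let $C_j$ be the complex geodesic orthogonal to $C_{j-1}$ and~$C_{j+1}$. Then $a_j^{-1}C_{j+\ell}\to C_\ell^*$ for each $\ell$, uniformly in~$j$. Let $R_j$ be the reflection in $C_j$, and put
$$b_j=b(C_{j-1},C_j,C_{j+1},C_{j+2}),\qquad K_j=b_jK^*.$$
We have $C_{j+2m}=wC_j$ and $K_{j+2m}=wK_j$. Moreover, for each $\ell$,
\begin{equation}\label{eq-limit}
a_j^{-1}b_{j+\ell}\to T_\ell\quad\text{as }m\to\infty,\text{ uniformly in }j.
\end{equation}

Let $\calL$ be the graph whose vertices are the pairs $(g,j)\in G\times\Z$, modulo the identification of $(gw,j)$ with $(g,j+2m)$, and whose edges join $(g,j)$ to $(g,j+1)$. It is a disjoint union of lines. The group $G$ acts freely on its vertices, with $2m$ orbits. Assign to $(g,j)$ the reflection $gR_jg^{-1}$ and the set $gK_j$. Conditions (1) and (2) of Lemma~\ref{lem-pingpong} hold by construction.

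To check the other conditions, lift a smooth Riemannian metric from the compact manifold $E/G$ to~$E$, and denote its distance by~$d$. Let $K'$ be a compact neighbourhood of $K^*$ in $\cchp\setminus\{\infty\}$. By~\eqref{eq-limit} we have $K_j\subset a_jK'$ for large~$m$. In the affine chart $z_3=1$, the set $\delta_\eps K'$ lies within distance $O(\eps)$ of~$0$. The elements $k_t$, $0\le t\le1$, form a compact family. Hence, for large~$m$, the set $K_j$ lies in $E$ and within distance $A\eps$ of $\lambda(j\eps)$, where $A$ does not depend on $j$ or~$m$. This gives~(4).

Suppose that $K_j$ meets $gK_{j'}$. Then $d(\lambda(j\eps),g\lambda(j'\eps))\le2A\eps$. The curve $\lambda$ induces a smooth embedding of a circle in $E/G$, and $G$ acts freely on~$E$. So for large $m$ we must have $(g,j')=(1,j+\ell)$ with $|\ell|\le\ell_0$, where $\ell_0$ does not depend on $j$ or~$m$. For the finitely many $\ell$ with $2\le|\ell|\le\ell_0$, the sets $K_j$ and $K_{j+\ell}$ are disjoint for large $m$, by \eqref{eq-limit} and~(K3). This gives~(3).

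Lemma~\ref{lem-pingpong} now applies, and comparing presentations shows that
$$W(\calL)\rtimes G\cong G*_{\<w\>}Q_m,$$
where $R_j$ corresponds to~$r_j$.

Finally, fix a large $m$. Move the complex geodesics $C_j$ with $j$ even slightly, keeping the relation $C_{j+2m}=wC_j$, and repeat the construction. Conditions (1) and (2) still hold. Conditions (3) and (4) persist, because there are only finitely many orbits of the compact sets $K_j$ and $G$ acts properly on~$E$. In this way the distance between $C_0$ and $C_2$ varies over an interval. The translation length of $R_0R_2$ is twice this distance.\qed

\section{Kapovich's Problem}\label{sec-problem}

\noindent{\bf Proof of Theorem~\ref{main}:}
Let $F<G$ be as in Theorem~\ref{fibre}. Choose a basis $f_1,\dots,f_{85}$ of $F$ and put
$$w=f_1^2f_2^2\cdots f_{85}^2.$$
For large $m$, Theorem~\ref{necklace} gives a convex cocompact group $\Gamma\cong G*_{\<w\>}Q_m$ with $\Omega(\Gamma)\ne\varnothing$. By the normal form theorem for amalgams, $F$ and $Q_m$ generate a subgroup
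$$\Delta\cong F*_{\<w\>}Q_m.$$

The group $F$ is the fundamental group of a non-orientable surface of genus $85$ with one boundary circle, which represents~$w$. Hence $\Delta$ is the group of the closed $2$-orbifold obtained from this surface by turning the boundary into $2m$ mirrors meeting at right angles (see~\cite{Mac}). This orbifold has Euler characteristic $-84-m/2$, so it is hyperbolic.

Define a homomorphism $\Delta\to(\Z/2\Z)^2$ by sending every $f_i$, and every $r_j$ with $j$ even, to $(1,0)$, and every $r_j$ with $j$ odd to $(0,1)$. Let $\Sigma$ be its kernel. The non-trivial elements of finite order in $\Delta$ are conjugate to some $r_j$ or $r_jr_{j+1}$, so $\Sigma$ is torsion-free. All the generators $f_i$ and $r_j$ reverse orientation, so $\Sigma$ preserves it. Thus $\Sigma$ is the fundamental group of a closed orientable surface of Euler characteristic $-336-2m$. Its genus is $169+m$, so every sufficiently large genus occurs.

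Since $\Sigma$ is a torsion-free subgroup of the convex cocompact group $\Gamma$, it is discrete and its non-trivial elements are loxodromic. Moreover $\Omega(\Sigma)\supset\Omega(\Gamma)\ne\varnothing$. This proves (b) and~(c).

Suppose that $\Sigma$ is geometrically finite. As it has no parabolic elements, it is convex cocompact. Every finitely generated subgroup of a closed surface group is undistorted. So $F\cap\Sigma$, which has index $2$ in $F$, is convex cocompact. Then so is $F$, contrary to Theorem~\ref{fibre}(c). This proves~(a).

Conjugation by the holomorphic isometry $R_0$ preserves the Toledo invariant. It also induces an automorphism of $\Sigma$ that reverses the orientation of the surface. Hence the Toledo invariant is~$0$.

Finally, $r_0r_2\in\Sigma$, and by Theorem~\ref{necklace} its translation length can take uncountably many values. A countable group has only countably many translation lengths, so we obtain uncountably many conjugacy classes of groups~$\Sigma$.\qed

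\begin{rem}
The mechanism differs from the one seen in triangle groups, since no word becomes parabolic. Instead, infinitely many conjugacy classes have the same translation length. Take $f\in F\setminus\{1\}$ and $t\in G\setminus F$. The elements $t^kft^{-k}$, $k\in\Z$, all have the same translation length. They are pairwise non-conjugate in~$F$, because the hyperbolic group $G$ contains no copy of~$\Z^2$.
\end{rem}

\begin{rem}
Two questions are not settled here. First, the genus in Theorem~\ref{main} is at least $171$ and depends on the Legendrian curve; we do not know whether small genera occur. Second, in real hyperbolic $3$-space geometrically infinite surface groups arise as limits of quasi-Fuchsian groups. We do not know whether the groups of Theorem~\ref{main} are limits of convex cocompact representations.
\end{rem}

\begin{thebibliography}{MPP}

\bibitem[Ap]{Ap} B.~Apanasov, \emph{Geometry and topology of complex hyperbolic and CR-manifolds}, arXiv:math/9701212.

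\bibitem[Be]{Be} L.~Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups~I}, Ann. of Math. \textbf{91} (1970), 570--600.

\bibitem[BB]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997), 445--470.

\bibitem[BM]{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. \textbf{4} (1991), 469--481.

\bibitem[Bo]{Bo} B.~H. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. \textbf{77} (1995), 229--274.

\bibitem[Da]{Da} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DG]{DG} F.~Dutenhefner and N.~Gusevskii, \emph{Complex hyperbolic Kleinian groups with limit set a wild knot}, Topology \textbf{43} (2004), 677--696.

\bibitem[Ge]{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

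\bibitem[Go]{Gol} W.~M. Goldman, \emph{Complex hyperbolic geometry}, Oxford University Press, 1999.

\bibitem[GP]{GP} W.~M. Goldman and J.~R. Parker, \emph{Complex hyperbolic ideal triangle groups}, J. Reine Angew. Math. \textbf{425} (1992), 71--86.

\bibitem[Gr]{Gr} J.~Granier, \emph{Groupes discrets en g\'eom\'etrie hyperbolique: aspects effectifs}, PhD thesis, Universit\'e de Fribourg, 2015.

\bibitem[GLT]{GLT} M.~Gromov, H.~B. Lawson and W.~Thurston, \emph{Hyperbolic $4$-manifolds and conformally flat $3$-manifolds}, Publ. Math. IH\'ES \textbf{68} (1988), 27--45.

\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[JNW]{JNW} K.~Jankiewicz, S.~Norin and D.~T. Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu \textbf{20} (2021), 957--987.

\bibitem[Ka1]{Ka98} M.~Kapovich, \emph{On normal subgroups in the fundamental groups of complex surfaces}, arXiv:math/9808085.

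\bibitem[Ka2]{Ka19} M.~Kapovich, \emph{Lectures on complex hyperbolic Kleinian groups}, arXiv:1911.12806.

\bibitem[KP]{KP} M.~Kapovich and L.~Potyagailo, \emph{On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three}, Topology Appl. \textbf{40} (1991), 83--91.

\bibitem[LX]{LX} W.~Liao and B.~Xie, \emph{Discreteness of the complex hyperbolic ultra-parallel triangle groups}, arXiv:2504.04407.

\bibitem[Ma]{Mac} A.~M. Macbeath, \emph{The classification of non-euclidean plane crystallographic groups}, Canad. J. Math. \textbf{19} (1967), 1192--1205.

\bibitem[MPP]{MPP} A.~Monaghan, J.~R. Parker and A.~Pratoussevitch, \emph{Discreteness of ultra-parallel complex hyperbolic triangle groups of type $[m_1,m_2,0]$}, arXiv:1807.03211.

\bibitem[PP]{PP} J.~R. Parker and I.~D. Platis, \emph{Open sets of maximal dimension in complex hyperbolic quasi-Fuchsian space}, J. Differential Geom. \textbf{73} (2006), 319--350.

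\bibitem[PWX]{PWX} J.~R. Parker, J.~Wang and B.~Xie, \emph{Complex hyperbolic $(3,3,n)$ triangle groups}, Pacific J. Math. \textbf{280} (2016), 433--453.

\bibitem[Ru]{Ru} W.~Rudin, \emph{Function theory in the unit ball of $\C^n$}, Springer, 1980.

\bibitem[Sch]{Sch} R.~E. Schwartz, \emph{Complex hyperbolic triangle groups}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 339--349.

\bibitem[Wi]{Wi} P.~Will, \emph{The punctured torus and Lagrangian triangle groups in $\PU(2,1)$}, J. Reine Angew. Math. \textbf{602} (2007), 95--121.

\end{thebibliography}

\end{document}
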